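\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[all,cmtip]{xy}
\usepackage[left=3cm,right=3cm,bottom=3cm,top=2.5cm]{geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\finSet}{\mathcal{F}(G)}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\WSF}{\mathsf{WSF}}
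\newcommand{\Int}{\mathrm{Int}}

\begin{document}

\title[Maximal entropy for Abelian sandpiles on amenable groups]{Uniqueness of the measure of maximal entropy for Abelian sandpiles on amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Abelian sandpile model on a Cayley graph of a finitely generated amenable group that is not virtually cyclic, and prove that its subshift of recurrent configurations has exactly one measure of maximal entropy. For $\Z^d$, $d\geq 2$, this settles a problem left open by Schmidt and Verbitskiy. First, we relate minimal sandpile patterns to negatively associated events for spanning trees. Next, we show that any distribution on the recurrent configurations of a finite set has nearly the local statistics of the sandpile measure, except at a number of interior sites bounded by a multiple of its entropy deficit. Finally, we deduce uniqueness, completely positive entropy, and exponential bounds for the deviations of averages over arbitrary finite sets.
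\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A finite system in which no admissible state is preferred has an evident equilibrium: the uniform distribution, which is the only maximizer of Shannon entropy. For an infinite system there are two substitutes. One may take limits of uniform distributions in growing volumes, or one may maximize the entropy per site among translation invariant measures. The solutions of the second problem are the \emph{measures of maximal entropy}. Since entropy per site ignores whatever happens on a vanishing fraction of the volume, several of them may coexist, even under simple local constraints \cite{BS}. Such coexistence is one of the usual meanings of a phase transition.

We study this question for the \emph{Abelian sandpile model} of Bak, Tang, and Wiesenfeld \cite{BTW} and Dhar \cite{Dhar}, the basic example of self-organized criticality (see \cite{Jarai} for a survey). Each site $g$ of a finite piece $V$ of a graph holds a number $x(g)$ of grains. A site with at least as many grains as neighbors topples, sending one grain to each neighbor, and the grains that leave $V$ are lost. Adding grains at random and toppling until no site can topple defines a Markov chain. Its stationary distribution is uniform on the set $\cR_V$ of \emph{recurrent} configurations. These are the stable configurations such that every nonempty $F\subseteq V$ contains a site $g$ with
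$$
x(g)\geq \deg_F(g),
$$
where $\deg_F(g)$ is the number of neighbors of $g$ in $F$. On a Cayley graph of a group $G$, imposing this condition on all finite sets $F$ defines a subshift $\cR$, the \emph{sandpile shift}. We recall what is known about its equilibrium in different settings.

On one-dimensional graphs there can be more than one equilibrium. J\'arai and Lyons \cite{JL} showed that the sandpile on a ladder has exactly two ergodic measures of maximal entropy.

On $\Z^d$ with $d\geq2$, Athreya and J\'arai \cite{AJ} proved that the uniform distributions on $\cR_V$ converge to an invariant measure $\nu$, the \emph{sandpile measure}, and J\'arai and Redig \cite{JR} proved that $\nu$ is tail trivial. Schmidt and Verbitskiy \cite{SV} studied $\cR$ as a dynamical system, by mapping it onto an algebraic system of the same entropy called the harmonic model. They proved uniqueness of the measure of maximal entropy for the \emph{dissipative} variant, in which every toppling destroys grains, and left the problem open for the original, critical model. We know of no previous solution in any dimension $d\geq 2$. The analogous problem for spanning forests was solved by Burton and Pemantle \cite{BP} and Sheffield \cite{Sheffield}, and in finite volume recurrent configurations are in bijection with spanning trees \cite{MD2}. However, the bijection is not local. For $d\geq5$, the description of $\nu$ that it provides involves a random ordering of the infinitely many trees of the forest \cite{AJ,JR}.

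On more general graphs, J\'arai and Werning \cite{JW} constructed the sandpile measure whenever the trees of the wired spanning forest have one end. They expressed it through the \emph{minimal} patterns, whose probabilities had been computed on lattices by Majumdar and Dhar \cite{MD1}. This is the closest earlier work on the combinatorial side, and we will rely on its decomposition.

Our strategy comes from the thermodynamic formalism for amenable groups of Beltr\'an, Bissacot, Borsato, and Brice\~no \cite{BBBB}. Following \cite{DFR}, they compare infinite and finite volumes through an infimum rule. Then, extending an argument that goes back to Lanford and Ruelle \cite{LR} (see also \cite{Georgii,BGMT}), they show that equilibrium measures are DLR measures \cite[\S5.6]{BBBB}. Their proof has two steps. At equilibrium, the relative entropy with respect to a reference measure is negligible compared with the volume. When it is shared among many disjoint tiles, some tile receives almost none, and invariance turns this into a local identity.

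We keep this scheme. The constraints of $\cR$ have unbounded range, so we have no quasilocal specification at our disposal, and DLR equations alone would not give uniqueness. We replace them with two one-sided estimates. The first says that minimal patterns are not rarer than they should be. The second says that any recurrent pattern is at least as likely as a minimal one with the same surroundings. Together they give lower bounds for the probabilities of a family of disjoint events. These bounds add up to one, so all of them must be attained.

Our main result, Theorem \ref{thm:unique}, is that $\nu$ is the only measure of maximal entropy of $\cR$ for every finitely generated amenable group that is not virtually cyclic and every finite symmetric generating set. It follows from an inequality in finite volume, Theorem \ref{thm:stability}, which does not require amenability. Given a finite window and $\epsilon>0$, there is a constant $C$ such that, for every finite $V$ and every distribution $\lambda$ on $\cR_V$, the number of interior positions of the window at which $\lambda$ differs from $\nu$ by more than $\epsilon$ is at most
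$$
C\left(\log|\cR_V|-H(\lambda)\right).
$$
The same inequality shows that $\nu$ has completely positive entropy in the amenable case, and that averages over arbitrary finite sets concentrate exponentially in the size of the set.

The sections are arranged as follows. In Section \ref{sec:prelim}, we fix notation and state the results on entropy and spanning trees that we use. In Section \ref{sec:minimal}, we develop the combinatorics of minimal patterns. Next, in Section \ref{sec:deficit}, we prove the two one-sided estimates, the inequality above, and the concentration bound. In Section \ref{sec:unique}, we prove uniqueness and completely positive entropy. Lastly, in Section \ref{sec:final}, we specialize to $\Z^d$ and discuss the hypotheses.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cayley graphs and the space $A^G$}

Throughout, $G$ is an infinite group generated by a finite set $S=S^{-1}$ with $1_G\notin S$, and $\Gamma$ is the {\bf Cayley graph} with edges $\{g,sg\}$, for $g\in G$ and $s\in S$. Right translations are automorphisms of $\Gamma$. We write $\finSet$ for the family of nonempty finite subsets of $G$ and, for $F,K,V\subseteq G$,
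$$
\deg_F(g):=|Sg\cap F|\qquad\text{and}\qquad \Int_K(V):=\{g\in G: Kg\subseteq V\}.
$$
We say that $\varphi(V)\to L$ {\bf as $V\uparrow G$} if for every $\delta>0$ there is $K\in\finSet$ such that $|\varphi(V)-L|\leq\delta$ for all finite $V\supseteq K$.

The group $G$ is {\bf amenable} if it has a {\bf F{\o}lner sequence}, that is, a sequence $\{V_n\}_n$ in $\finSet$ with $|SV_n\setminus V_n|/|V_n|\to0$. In that case $|\Int_K(V_n)|/|V_n|\to1$ for every $K\in\finSet$. Amenability is not used in Sections \ref{sec:minimal} and \ref{sec:deficit}.

Let $A:=\{0,1,\dots,|S|-1\}$. The group acts on $A^G$ by $(g\cdot x)(h)=x(hg)$, and a {\bf subshift} is a nonempty closed invariant subset of $A^G$. A {\bf pattern} on $W$ is an element $u\in A^W$. We denote by $x_W$ the restriction of $x$ to $W$, by $[u]$ the event $\{x:x_W=u\}$, and by $uz$ the concatenation of patterns with disjoint domains. The translate $u^g\in A^{Wg}$ is given by $u^g(hg)=u(h)$.

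If $\lambda$ is a probability measure on $A^V$ and $Qg\subseteq V$ is finite, let $\lambda_{Q,g}$ be the probability measure on $A^Q$ given by
$$
\lambda_{Q,g}(w):=\lambda[w^g],
$$
and put $\lambda_Q:=\lambda_{Q,1_G}$. If $\mu$ is an invariant measure on $A^G$, then $\mu_{Q,g}=\mu_Q$ for all $g$. We compare probability measures on a finite set in the total variation distance $\|p-p'\|:=\max_B\,(p(B)-p'(B))$. Finally, $a^+:=\max\{a,0\}$.

\subsection{Entropy and the infimum rule}

We denote Shannon entropy by $H$, the Kolmogorov--Sinai entropy of an invariant probability measure $\mu$ by $h(\mu)$, and the topological entropy of a subshift $Y$ by $h(Y)$.

\begin{theorem}[{see \cite{DFR}, \cite[Chapter 9]{KL}, and \cite[\S3]{BBBB}}]\label{thm:entropy}
Suppose that $G$ is amenable, and let $\{V_n\}_n$ be a F{\o}lner sequence.
\begin{enumerate}
\item[$i)$] Every invariant probability measure $\mu$ on $A^G$ satisfies the {\bf infimum rule}
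$$
h(\mu)=\lim_{n\to\infty}\frac{H(\mu_{V_n})}{|V_n|}=\inf_{V\in\finSet}\frac{H(\mu_V)}{|V|}.
$$
\item[$ii)$] Every subshift $Y\subseteq A^G$ satisfies
$$
h(Y)=\lim_{n\to\infty}\frac{\log|\{y_{V_n}:y\in Y\}|}{|V_n|}=\max_\mu h(\mu),
$$
where $\mu$ ranges over the invariant probability measures on $Y$.
\end{enumerate}
\end{theorem}

A measure attaining the maximum in $ii)$ is a {\bf measure of maximal entropy} of $Y$.

\subsection{Sandpiles and spanning trees}

\begin{definition}
Given $V\subseteq G$, we call $x\in A^V$ {\bf recurrent} if every nonempty finite $F\subseteq V$ contains a site $g$ with $x(g)\geq\deg_F(g)$. The set of recurrent elements of $A^V$ is denoted by $\cR_V$, and $\cR:=\cR_G$ is the {\bf sandpile shift}. For finite $V$, we let $\sm_V$ be the uniform probability measure on $\cR_V$.
\end{definition}

Restrictions and translates of recurrent patterns are recurrent. Let $\tau(\Sigma)$ be the number of spanning trees of a finite multigraph $\Sigma$, where spanning trees are regarded as sets of edges.

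\begin{theorem}[{\cite{Dhar,MD2}; see also \cite{Jarai}}]\label{thm:dhar}
Let $\Sigma$ be a finite loopless multigraph with a distinguished vertex, the {\bf sink}, and let $U$ be the set of its other vertices. Then $\tau(\Sigma)$ is the number of functions $x\colon U\to\{0,1,2,\dots\}$ such that
\begin{enumerate}
\item[$i)$] $x(g)$ is smaller than the degree of $g$ in $\Sigma$, for every $g\in U$; and
\item[$ii)$] every nonempty $F\subseteq U$ contains a vertex $g$ that is joined to $F$ by at most $x(g)$ edges.
\end{enumerate}
\end{theorem}

This is usually stated for connected $\Sigma$. Otherwise both numbers are zero, as one sees by taking for $F$ a component that misses the sink.

For $V\in\finSet$, the {\bf wired graph} $\Gamma_V$ is obtained from $\Gamma$ by collapsing $G\setminus V$ to a sink and erasing loops. It is connected, and its edge set is the set $\sE(V)$ of edges of $\Gamma$ with at least one endpoint in $V$. By Theorem \ref{thm:dhar}, $|\cR_V|=\tau(\Gamma_V)$. Let $\sP_V$ be the uniform probability measure on the spanning trees of $\Gamma_V$.

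\begin{theorem}\label{thm:trees}
The measures $\sP_V$ have the following properties.
\begin{enumerate}
\item[$i)$] {\rm (Negative association \cite{FM,Lyons}.)} If $f_1,\dots,f_m$ are non-negative increasing functions of a set of edges, depending on pairwise disjoint subsets of $\sE(V)$, then
$$
\int\prod_i f_i\,d\sP_V\leq\prod_i\int f_i\,d\sP_V.
$$
\item[$ii)$] {\rm (\cite{Pemantle,BLPS}.)} There is a probability measure $\WSF$ on the spanning forests of $\Gamma$, the {\bf wired spanning forest}, such that $\sP_V(L)\to\WSF(L)$ as $V\uparrow G$, for every event $L$ that depends on finitely many edges.
\item[$iii)$] {\rm (\cite{BLPS}.)} If $G$ is not virtually cyclic, then $\WSF$-almost surely every component of the forest is an infinite tree with exactly one end.
\end{enumerate}
\end{theorem}

\section{Minimal patterns}\label{sec:minimal}

In this section we identify a family of disjoint events whose probabilities can be read off from spanning trees. The ideas are those of Majumdar and Dhar \cite{MD1} and J\'arai and Werning \cite{JW}. We include proofs because we need the statements in a local form and for many patterns at once.

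\subsection{Minimal patterns and spanning trees}

Recurrence is often described by saying that all sites can be burnt one at a time, where a site may burn when its value is at least its number of unburnt neighbors. We first consider the patterns that burn while a given set $W$ is kept unburnt.

\begin{definition}
For $W\subseteq V$ in $\finSet$, let $\cA_V(W)$ be the set of $z\in A^{V\setminus W}$ such that every nonempty $F\subseteq V\setminus W$ contains a site $g$ with $z(g)\geq\deg_{F\cup W}(g)$. A pattern $u\in\cR_W$ is {\bf minimal} if $\sum_{g\in W}u(g)$ equals the number $e(W)$ of edges with both endpoints in $W$.
\end{definition}

Let $\Gamma_V-W$ be the graph obtained from $\Gamma_V$ by deleting the vertices of $W$, and set
$$
q_V(W):=\frac{\tau(\Gamma_V-W)}{\tau(\Gamma_V)}.
$$
Notice that $q_{Vg}(Wg)=q_V(W)$ for every $g\in G$.

\begin{lemma}\label{lem:minimal}
Let $W\subseteq V$ be in $\finSet$.
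\begin{enumerate}
\item[$i)$] $|\cA_V(W)|=\tau(\Gamma_V-W)$.
\item[$ii)$] If $v\in\cR_W$ and $z\in\cA_V(W)$, then $vz\in\cR_V$.
\item[$iii)$] There is a minimal pattern on $W$. If $u\in\cR_W$ is minimal and $uz\in\cR_V$, then $z\in\cA_V(W)$.
\end{enumerate}
In particular, $\sm_V[u]=q_V(W)$ for every minimal $u\in\cR_W$. Moreover, if $u$ is replaced by any $v\in\cR_W$ in an element of $\cR_V\cap[u]$, the result is again in $\cR_V$.
\end{lemma}

\begin{proof}
$i)$ A site $g\in V\setminus W$ has degree $|S|-\deg_W(g)$ in $\Gamma_V-W$. If $z\in\cA_V(W)$, taking $F=\{g\}$ shows that $z(g)\geq\deg_W(g)$. Hence $z\mapsto z-\deg_W$ is a bijection from $\cA_V(W)$ onto the set of functions counted by Theorem \ref{thm:dhar} for $\Gamma_V-W$.

$ii)$ Let $F\subseteq V$ be nonempty. If $F\subseteq W$, we use the recurrence of $v$. Otherwise, there is $g\in F\setminus W$ with $z(g)\geq\deg_{F\cup W}(g)\geq\deg_F(g)$.

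$iii)$ List the sites of $W$ by non-decreasing distance to $G\setminus W$, and let $u(g)$ be the number of neighbors of $g$ that come later in the list. Every $g\in W$ has a neighbor that is outside $W$ or earlier in the list, so $u(g)\in A$. The earliest site $g$ of a nonempty set $F\subseteq W$ satisfies $u(g)\geq\deg_F(g)$, and $\sum_g u(g)=e(W)$. Thus $u$ is minimal.

Now let $u$ be any minimal pattern on $W$, let $x=uz\in\cR_V$, and let $F\subseteq V\setminus W$ be nonempty. Applying the definition of recurrence repeatedly, we can list $F\cup W$ so that $x(g)$ is at least the number of later neighbors of $g$, for every $g$ in the list. Summing over $g\in W$ gives
$$
e(W)=\sum_{g\in W}u(g)\geq e(W)+\left|\{(g,g')\in W\times F: g'\text{ is a later neighbor of }g\}\right|.
$$
Therefore every site of $F$ precedes all its neighbors in $W$. The earliest site $g$ of $F$ then precedes all its neighbors in $F\cup W$, so $z(g)\geq\deg_{F\cup W}(g)$.

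The last two assertions follow from $i)$--$iii)$ and $|\cR_V|=\tau(\Gamma_V)$.
\end{proof}

Given $W\in\finSet$ and a spanning tree $t$ of $\Gamma_W$, consider the following event for a set of edges $T$:
$$
L(W,t):=\{T: T\cap\sE(W)\subseteq t\}.
$$
It is decreasing and depends only on the edges in $\sE(W)$.

\begin{lemma}\label{lem:leaf}
For $W\subseteq V$ in $\finSet$ and any spanning tree $t$ of $\Gamma_W$, we have $\sP_V(L(W,t))=q_V(W)$. Consequently, the limit
$$
q(W):=\lim_{V\uparrow G}q_V(W)
$$
exists and equals $\WSF(L(W,t))$ for every such $t$.
\end{lemma}

\begin{proof}
If $T$ is a spanning tree of $\Gamma_V$, then $T\cap\sE(W)$ connects every site of $W$ to the complement of $W$. So $T\in L(W,t)$ if and only if $T\cap\sE(W)=t$. The edges of $t$ inside $W$ split $W$ into trees, and each of these is joined to the complement of $W$ by exactly one edge of $t$. Attaching such pendant trees neither creates cycles nor joins components. Thus $T\mapsto T\setminus t$ is a bijection from the spanning trees of $\Gamma_V$ in $L(W,t)$ onto the spanning trees of $\Gamma_V-W$. The second assertion follows from Theorem \ref{thm:trees} $ii)$.
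\end{proof}

We say that $W_1,\dots,W_m$ are {\bf separated} if they are pairwise disjoint and no edge joins two of them. In that case the sets $\sE(W_i)$ are pairwise disjoint.

\begin{proposition}\label{prop:joint}
Let $W_1,\dots,W_m$ be separated nonempty subsets of $V\in\finSet$. For each $i$, let $u_i$ be a minimal pattern on $W_i$ and $t_i$ a spanning tree of $\Gamma_{W_i}$. Then the indicators of the events $[u_1],\dots,[u_m]$ under $\sm_V$ have the same joint law as the indicators of $L(W_1,t_1),\dots,L(W_m,t_m)$ under $\sP_V$.
\end{proposition}

\begin{proof}
Let $I\subseteq\{1,\dots,m\}$ be nonempty and put $W=\bigcup_{i\in I}W_i$. Since the sets are separated, the concatenation of the patterns $u_i$, $i\in I$, is a minimal pattern on $W$, and $t=\bigcup_{i\in I}t_i$ is a spanning tree of $\Gamma_W$. By Lemmas \ref{lem:minimal} and \ref{lem:leaf},
$$
\sm_V\Big(\bigcap_{i\in I}[u_i]\Big)=q_V(W)=\sP_V(L(W,t))=\sP_V\Big(\bigcap_{i\in I}L(W_i,t_i)\Big).
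$$
By inclusion--exclusion, these probabilities determine the joint laws.
\end{proof}

\subsection{A family of disjoint events}

Fix $Q\in\finSet$. We classify configurations by the set of sites that cannot burn while $Q$ is kept unburnt. Let $\cI_Q$ be the set of pairs $(W,v)$ such that
$$
Q\subseteq W\in\finSet,\qquad v\in\cR_W,\qquad\text{and}\qquad v(g)<\deg_W(g)\ \text{ for all }g\in W\setminus Q.
$$
For $(W,v)\in\cI_Q$ and a finite set $K\supseteq W$, define
$$
E_K(W,v):=\{vz: z\in\cA_K(W)\}\subseteq\cR_K.
$$

\begin{proposition}\label{prop:partition}
Let $Q\in\finSet$.
\begin{enumerate}
\item[$i)$] For each $K\in\finSet$, the sets $E_K(W,v)$ with $(W,v)\in\cI_Q$ and $W\subseteq K$ are pairwise disjoint.
\item[$ii)$] If $G$ is not virtually cyclic, then $\sum_{(W,v)\in\cI_Q}q(W)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
$i)$ Let $x\in E_K(W,v)\cap E_K(W',v')$ and suppose that $F=W'\setminus W$ is nonempty. Since $F\subseteq W'\setminus Q$, every $g\in F$ satisfies
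$$
x(g)<\deg_{W'}(g)\leq\deg_{F\cup W}(g).
$$
This contradicts $x_{K\setminus W}\in\cA_K(W)$. By symmetry $W=W'$, and then $v=x_W=v'$.

$ii)$ By Lemma \ref{lem:minimal}, $\sm_V(E_V(W,v))=q_V(W)$ whenever $W\subseteq V$. Applying $i)$ to a finite subset of $\cI_Q$ and letting $V\uparrow G$, we see that the sum is at most $1$.

For the reverse inequality, let $\Gamma_W^Q$ be obtained from $\Gamma_W$ by deleting the edges between $W\setminus Q$ and the sink. In this graph, a site $g\in W\setminus Q$ has degree $\deg_W(g)$ and a site of $Q$ has degree $|S|$. So, by Theorem \ref{thm:dhar},
\begin{equation}\label{eq:count}
|\{v:(W,v)\in\cI_Q\}|=\tau(\Gamma_W^Q).
\end{equation}

Let $T$ be a spanning forest of $\Gamma$ whose components are infinite trees with one end. Each site is the origin of a unique infinite simple path in $T$, its ray. Call the first edge of this ray the outgoing edge of the site. Every edge of $T$ is the outgoing edge of exactly one of its endpoints, and only finitely many rays pass through a given site. Hence the set $W$ of sites whose ray meets $Q$ is finite and contains $Q$.

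The outgoing edge of a site outside $W$ ends outside $W$, and the outgoing edge of a site in $W\setminus Q$ ends in $W$. Therefore $t:=T\cap\sE(W)$ consists of the $|W|$ outgoing edges of the sites of $W$. These edges connect every site of $W$ to $G\setminus W$, and they leave $W$ only from $Q$. In other words, $t$ is a spanning tree of $\Gamma_W^Q$, and $T\in L(W,t)$.

By Theorem \ref{thm:trees} $iii)$, this applies to $\WSF$-almost every $T$. Using Lemma \ref{lem:leaf} and equation \eqref{eq:count}, we obtain
$$
1\leq\sum_{W\supseteq Q}\ \sum_{t}\WSF(L(W,t))=\sum_{W\supseteq Q}\tau(\Gamma_W^Q)\,q(W)=\sum_{(W,v)\in\cI_Q}q(W),
$$
where $t$ ranges over the spanning trees of $\Gamma_W^Q$.
\end{proof}

Thus, when $G$ is not virtually cyclic, the formula
\begin{equation}\label{eq:pQ}
p_Q(w):=\sum_{(W,v)\in\cI_Q:\ v_Q=w}q(W),\qquad w\in A^Q,
\end{equation}
defines a probability measure on $A^Q$.

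\section{Entropy deficit and local statistics}\label{sec:deficit}

The {\bf entropy deficit} of a probability measure $\lambda$ on $\cR_V$, for $V\in\finSet$, is
$$
\cD(\lambda):=\log|\cR_V|-H(\lambda)\geq0.
$$
It is the relative entropy of $\lambda$ with respect to $\sm_V$. This section is devoted to the following result, in which the constant $C$ does not depend on the volume and $\lambda$ need not have any invariance.

\begin{theorem}\label{thm:stability}
Suppose that $G$ is not virtually cyclic. For every $Q\in\finSet$ and $0<\epsilon<1$, there exist a finite set $K\supseteq Q\cup\{1_G\}$ and $C>0$ such that, for every $V\in\finSet$ and every probability measure $\lambda$ on $\cR_V$,
$$
\left|\left\{g\in\Int_K(V):\|\lambda_{Q,g}-p_Q\|>\epsilon\right\}\right|\leq C\,\cD(\lambda).
$$
\end{theorem}

\subsection{Two one-sided estimates}

Both estimates share the deficit among a family of disjoint regions. The first one concerns the frequency of minimal patterns.

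\begin{proposition}\label{prop:frequency}
Let $W_1,\dots,W_m$ be separated nonempty subsets of $V\in\finSet$, and let $u_i$ be a minimal pattern on $W_i$. Then every probability measure $\lambda$ on $\cR_V$ satisfies
$$
\sum_{i=1}^m\left(\left(q_V(W_i)-\lambda[u_i]\right)^+\right)^2\leq\frac12\,\cD(\lambda).
$$
\end{proposition}

\begin{proof}
Put $q_i=q_V(W_i)$, $a_i=(q_i-\lambda[u_i])^+$, and $f=-\sum_i4a_i\mathbf 1_{[u_i]}$. Choose a spanning tree $t_i$ of $\Gamma_{W_i}$ and write $L_i=L(W_i,t_i)$. The functions $\exp(-4a_i\mathbf 1_{L_i})$ are positive, increasing, and depend on pairwise disjoint sets of edges. By Proposition \ref{prop:joint} and Theorem \ref{thm:trees} $i)$,
$$
\int e^f\,d\sm_V=\int\prod_i\exp(-4a_i\mathbf 1_{L_i})\,d\sP_V\leq\prod_i\left(1-q_i+q_ie^{-4a_i}\right).
$$
Hoeffding's lemma \cite{Hoeffding} states that $\log(1-q+qe^{s})\leq qs+s^2/8$ for $q\in[0,1]$ and $s\in\R$. Hence
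$$
\log\int e^f\,d\sm_V\leq\sum_i\left(-4a_iq_i+2a_i^2\right).
$$
On the other hand, Jensen's inequality gives $\int f\,d\lambda\leq\cD(\lambda)+\log\int e^f\,d\sm_V$. Combining the two bounds,
$$
\cD(\lambda)\geq\sum_i\left(4a_i(q_i-\lambda[u_i])-2a_i^2\right)=2\sum_ia_i^2. \qedhere
$$
\end{proof}

The second estimate takes the place of the DLR equations. It is a quantitative form, in finite volume, of an inequality of Garc\'ia-Ramos and Pavlov \cite{GRP} for measures of maximal entropy, which in turn extends a result of Meyerovitch \cite{Meyerovitch}.

\begin{proposition}\label{prop:replace}
Let $K_1,\dots,K_m$ be pairwise disjoint subsets of $V\in\finSet$, and let $u_i,v_i\in A^{K_i}$. Suppose that, for each $i$, replacing $u_i$ by $v_i$ maps $\cR_V\cap[u_i]$ into $\cR_V$. Then every probability measure $\lambda$ on $\cR_V$ satisfies
$$
\sum_{i=1}^m\left(\left(\lambda[u_i]-\lambda[v_i]\right)^+\right)^2\leq4\,\cD(\lambda).
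$$
\end{proposition}

\begin{proof}
Write $a_i=\lambda[u_i]$ and $b_i=\lambda[v_i]$. Discarding some indices, we may assume that $a_i>b_i$ for all $i$. Let $X$ have law $\lambda$. Independently for each $i$ with $X_{K_i}=u_i$, replace $u_i$ by $v_i$ with probability $(a_i-b_i)/(2a_i)$, and call the result $X'$. The replacements can be made one after another, so $X'\in\cR_V$ and $H(X')-H(X)\leq\cD(\lambda)$.

Put $X_i=X_{K_i}$ and $X'_i=X'_{K_i}$. Given $X$, the variables $X'_i$ are independent, and the conditional law of $X'_i$ depends only on $X_i$. Also, $X$ and $X'$ agree outside $\bigcup_iK_i$. Therefore,
\begin{align*}
H(X')-H(X)&=H(X'\mid X)-H(X\mid X')\\
&\geq\sum_i\left(H(X'_i\mid X_i)-H(X_i\mid X'_i)\right)\\
&=\sum_i\left(H(X'_i)-H(X_i)\right).
\end{align*}
The law of $X'_i$ is obtained from that of $X_i$ by replacing the two masses $a_i$ and $b_i$ with their average. Let $\psi(s)=-s\log s$. Since $\psi(s)+s^2/2$ is concave on $[0,1]$,
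$$
H(X'_i)-H(X_i)=2\psi\Big(\frac{a_i+b_i}{2}\Big)-\psi(a_i)-\psi(b_i)\geq\frac{(a_i-b_i)^2}{4},
$$
and summing over $i$ finishes the proof.
\end{proof}

\subsection{From lower bounds to local statistics}

We now combine the two estimates with the events of Proposition \ref{prop:partition}.

\begin{proof}[Proof (of Theorem \ref{thm:stability})]
By Proposition \ref{prop:partition} $ii)$, there is a finite set $\cJ\subseteq\cI_Q$ such that
\begin{equation}\label{eq:J}
\sum_{(W,v)\in\cJ}q(W)>1-\frac\epsilon2.
\end{equation}
Put $\delta=\epsilon/(6|\cJ|)$. By Lemma \ref{lem:leaf}, we can choose a finite set $K\ni1_G$ such that, for every $(W,v)\in\cJ$,
\begin{equation}\label{eq:K}
W\cup SW\subseteq K\qquad\text{and}\qquad|q_{V'}(W)-q(W)|\leq\delta\ \text{ for all finite }V'\supseteq K.
\end{equation}
Put $\delta'=\delta|A|^{-|K|}$, and fix a minimal pattern $u_W$ on each set $W$ that occurs in $\cJ$.

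Let $V$ and $\lambda$ be given. Call $g\in\Int_K(V)$ \emph{good} if, for every $(W,v)\in\cJ$,
\begin{enumerate}
\item[(a)] $\lambda[u_W^g]\geq q_V(Wg)-\delta$; and
\item[(b)] $\lambda[(vz)^g]\geq\lambda[(u_Wz)^g]-\delta'$ for every $z\in A^{K\setminus W}$.
\end{enumerate}

We first count the sites that are not good. A translate $Kg$ meets at most $|K|^2-1$ other translates $Kg'$. So $\Int_K(V)$ can be split into at most $|K|^2$ classes, in each of which the sets $Kg$ are pairwise disjoint. Fix a class and a pair $(W,v)\in\cJ$. By \eqref{eq:K}, the sets $Wg$ with $g$ in the class are separated. By Proposition \ref{prop:frequency}, condition (a) fails for at most $\cD(\lambda)/(2\delta^2)$ sites of the class.

Next, fix also $z\in A^{K\setminus W}$. Replacing $(u_Wz)^g$ by $(vz)^g$ amounts to replacing the minimal pattern $u_W^g$ by the recurrent pattern $v^g$, which preserves $\cR_V$ by Lemma \ref{lem:minimal}. By Proposition \ref{prop:replace}, the inequality in (b) fails for at most $4\cD(\lambda)/\delta'^2$ sites of the class. Altogether, at most $C\cD(\lambda)$ sites of $\Int_K(V)$ are not good, where
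$$
C:=|K|^2\,|\cJ|\left(\frac1{2\delta^2}+\frac{4|A|^{|K|}}{\delta'^2}\right).
$$

It remains to show that $\|\lambda_{Q,g}-p_Q\|\leq\epsilon$ when $g$ is good. Let $(W,v)\in\cJ$. The measure $\lambda_{K,g}$ is carried by $\cR_K$, so Lemma \ref{lem:minimal} $iii)$, applied in $K$, gives
$$
\sum_{z\in\cA_K(W)}\lambda[(u_Wz)^g]=\lambda[u_W^g].
$$
Moreover, $q_V(Wg)=q_{Vg^{-1}}(W)$ and $Vg^{-1}\supseteq K$. Using (b), (a), and \eqref{eq:K}, in this order,
$$
\lambda_{K,g}(E_K(W,v))=\sum_{z\in\cA_K(W)}\lambda[(vz)^g]\geq\lambda[u_W^g]-\delta\geq q_V(Wg)-2\delta\geq q(W)-3\delta.
$$
The sets $E_K(W,v)$ are pairwise disjoint, and every element of $E_K(W,v)$ restricts to $v_Q$ on $Q$. Hence, for any $B\subseteq A^Q$, equations \eqref{eq:pQ} and \eqref{eq:J} yield
$$
\lambda_{Q,g}(B)\geq\sum_{(W,v)\in\cJ:\ v_Q\in B}\left(q(W)-3\delta\right)\geq p_Q(B)-\frac\epsilon2-3|\cJ|\delta=p_Q(B)-\epsilon.
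$$
As $B$ was arbitrary, $\|\lambda_{Q,g}-p_Q\|\leq\epsilon$.
\end{proof}

\subsection{The sandpile measure and its large deviations}

The case of zero deficit recovers, for Cayley graphs, the existence of the infinite volume limit \cite{AJ,JW}.

\begin{corollary}\label{cor:limit}
Suppose that $G$ is not virtually cyclic. There is an invariant probability measure $\nu$, the {\bf sandpile measure}, such that
$$
\nu_Q=p_Q=\lim_{V\uparrow G}(\sm_V)_Q\qquad\text{for every }Q\in\finSet.
$$
The support of $\nu$ is $\cR$.
\end{corollary}

\begin{proof}
We have $\cD(\sm_V)=0$, and $1_G\in\Int_K(V)$ whenever $V\supseteq K$. So Theorem \ref{thm:stability} gives $(\sm_V)_Q\to p_Q$. The measures $p_Q$ are therefore consistent and carried by the sets $\cR_Q$, and they define a measure $\nu$ on $\cR$. It is invariant because $\sm_{Vg}[w^g]=\sm_V[w]$.

Let $x\in\cR$ and $Q\in\finSet$. By Proposition \ref{prop:partition} $ii)$, there is a finite $W\supseteq Q$ with $q(W)>0$. By Lemma \ref{lem:minimal}, $\sm_V[x_W]\geq q_V(W)$ for all finite $V\supseteq W$. Thus $\nu[x_Q]\geq\nu[x_W]\geq q(W)>0$.
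\end{proof}

The next consequence holds for sets $U$ of any shape.

\begin{corollary}\label{cor:ld}
Suppose that $G$ is not virtually cyclic. For every $Q\in\finSet$ and $0<\epsilon<1$ there is $c>0$ such that, for every $f\colon A^Q\to[0,1]$ and every $U\in\finSet$,
$$
\nu\left(\left\{x:\Big|\frac1{|U|}\sum_{g\in U}f\left((g\cdot x)_Q\right)-\int f\,d\nu_Q\Big|>\epsilon\right\}\right)\leq2e^{-c|U|}.
$$
\end{corollary}

\begin{proof}
Take $K$ and $C$ from Theorem \ref{thm:stability} for $Q$ and $\epsilon/2$, and let $V\supseteq KU$ be finite. Let $B\subseteq\cR_V$ be the event that the average exceeds $\int f\,d\nu_Q+\epsilon$. If $B\neq\emptyset$, then $\lambda=\sm_V(\,\cdot\mid B)$ has deficit $-\log\sm_V(B)$, and
$$
\epsilon|U|<\sum_{g\in U}\left(\int f\,d\lambda_{Q,g}-\int f\,d\nu_Q\right)\leq\sum_{g\in U}\|\lambda_{Q,g}-\nu_Q\|\leq\frac\epsilon2|U|-C\log\sm_V(B).
$$
So $\sm_V(B)\leq e^{-c|U|}$ with $c=\epsilon/(2C)$. The same argument applies to $1-f$. Both events depend only on the sites in $QU$, so we may let $V\uparrow G$.
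\end{proof}

\section{Measures of maximal entropy}\label{sec:unique}

In this section, $G$ is amenable and not virtually cyclic. In \S\ref{subsec:unique} we prove uniqueness, and in \S\ref{subsec:cpe} we show that the sandpile measure has no nontrivial factor of zero entropy. The following diagram summarizes the argument for uniqueness.
$$
\xymatrix@C=9em@R=3.5em{
\text{Maximal entropy}\ar@{=>}[r]^{\text{Infimum rule}}\ar@{=>}[d]_{\text{Theorem \ref{thm:unique}}}&\text{Negligible deficit}\ar@{=>}[d]^{\text{Propositions \ref{prop:frequency} and \ref{prop:replace}}}\\
\text{Sandpile measure}&\text{Local lower bounds}\ar@{=>}[l]^{\text{Proposition \ref{prop:partition}}}
}
$$

\subsection{Uniqueness}\label{subsec:unique}

A recurrent pattern on a set with holes need not extend to an element of $\cR$. We avoid this by choosing the F{\o}lner sequence suitably.

\begin{lemma}\label{lem:folner}
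There is a F{\o}lner sequence $\{V_n\}_n$ such that $\frac1{|V_n|}\log|\cR_{V_n}|\to h(\cR)$.
\end{lemma}

\begin{proof}
Start with any F{\o}lner sequence $\{U_n\}_n$, and let $V_n$ be the union of $U_n$ and the finite components of $\Gamma\setminus U_n$. Then $V_n$ is finite, $|V_n|\geq|U_n|$, and $SV_n\setminus V_n\subseteq SU_n\setminus U_n$. So $\{V_n\}_n$ is F{\o}lner.

Extend a pattern in $\cR_{V_n}$ by the value $|S|-1$ outside $V_n$. Suppose that $F\in\finSet$ is not contained in $V_n$. All components of $\Gamma\setminus V_n$ are infinite, so some $g\in F\setminus V_n$ has a neighbor outside $F$, and then $\deg_F(g)\leq|S|-1$. Hence the extension is recurrent. This proves that $\cR_{V_n}=\{x_{V_n}:x\in\cR\}$, and Theorem \ref{thm:entropy} $ii)$ applies.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:unique}
Let $G$ be a finitely generated amenable group that is not virtually cyclic, and let $S$ be any finite symmetric generating set with $1_G\notin S$. Then the sandpile measure $\nu$ is the unique measure of maximal entropy of the sandpile shift $\cR$. Moreover, every proper subshift of $\cR$ has entropy strictly smaller than $h(\cR)$.
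\end{theorem}

\begin{proof}
Let $\mu\neq\nu$ be an invariant probability measure on $\cR$. Choose $Q\in\finSet$ and $0<\epsilon<1$ with $\|\mu_Q-\nu_Q\|>\epsilon$. Take $K$ and $C$ from Theorem \ref{thm:stability}, and $\{V_n\}_n$ from Lemma \ref{lem:folner}. The measure $\mu_{V_n}$ is carried by $\cR_{V_n}$. By invariance, $\|\mu_{Q,g}-\nu_Q\|>\epsilon$ for every $g\in\Int_K(V_n)$. Theorem \ref{thm:stability} and the infimum rule then give
$$
|\Int_K(V_n)|\leq C\left(\log|\cR_{V_n}|-H(\mu_{V_n})\right)\leq C\left(\log|\cR_{V_n}|-|V_n|\,h(\mu)\right).
$$
Dividing by $|V_n|$ and letting $n\to\infty$, we get
$$
h(\mu)\leq h(\cR)-\frac1C.
$$
So $\mu$ does not have maximal entropy. Since a measure of maximal entropy exists, it must be $\nu$.

Finally, a subshift $Y\subseteq\cR$ with $h(Y)=h(\cR)$ carries a measure of entropy $h(\cR)$, which has to be $\nu$. By Corollary \ref{cor:limit}, $Y=\cR$.
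\end{proof}

\subsection{Completely positive entropy}\label{subsec:cpe}

For a finite Borel partition $\cP$ of $\cR$ and $V\in\finSet$, write $\cP^V=\bigvee_{g\in V}g^{-1}\cP$. Recall that $\nu$ has {\bf completely positive entropy} if $H_\nu(\cP^{V_n})/|V_n|\to0$, along a F{\o}lner sequence, holds only when $\cP$ has an atom of full measure. The limit does not depend on the F{\o}lner sequence. On $\Z^d$, this property also follows from the tail triviality proved in \cite{JR}.

\begin{theorem}\label{thm:cpe}
Under the hypotheses of Theorem \ref{thm:unique}, the measure $\nu$ has completely positive entropy.
\end{theorem}

\begin{proof}
Take $\{V_n\}_n$ from Lemma \ref{lem:folner}, and suppose that $H_\nu(\cP^{V_n})=o(|V_n|)$. All sums below run over atoms of positive measure. For an atom $a$ of $\cP^{V_n}$, let $\lambda^a$ be the law of $x_{V_n}$ under $\nu(\,\cdot\mid a)$. By the infimum rule and Theorem \ref{thm:unique},
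$$
\sum_a\nu(a)H(\lambda^a)\geq H(\nu_{V_n})-H_\nu(\cP^{V_n})\geq|V_n|\,h(\cR)-o(|V_n|).
$$
Hence $\sum_a\nu(a)\cD(\lambda^a)=o(|V_n|)$. Fix $Q$ and $\epsilon$, and take $K$ from Theorem \ref{thm:stability}. Since $\Int_K(V_n)\subseteq V_n$, that theorem gives
\begin{equation}\label{eq:cpe}
\sum_{g\in\Int_K(V_n)}\ \sum_a\nu(a)\,\|\lambda^a_{Q,g}-\nu_Q\|\leq\epsilon|V_n|+o(|V_n|).
\end{equation}
For $g\in V_n$, the partition $\cP^{V_n}$ refines $g^{-1}\cP$. By convexity of the distance and invariance of $\nu$, each inner sum in \eqref{eq:cpe} is at least
$$
\beta_Q:=\sum_{P\in\cP}\nu(P)\,\|\nu(\,\cdot\mid P)_Q-\nu_Q\|.
$$
It follows that $\beta_Q\leq\epsilon$. As $Q$ and $\epsilon$ were arbitrary, $\nu(\,\cdot\mid P)=\nu$ for every atom $P$ of positive measure, and so $\nu(P)=1$.
\end{proof}

\section{Final considerations}\label{sec:final}

We close by returning to the lattice and by commenting on the scope of the results.

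\subsection{The case $G=\Z^d$}

With the standard generators, $\cR$ is the critical sandpile model of \cite{SV}, up to adding $1$ to all heights, and $\nu$ is the measure constructed in \cite{AJ}. Theorem \ref{thm:unique} becomes the following statement.

\begin{corollary}
For every $d\geq2$, the critical Abelian sandpile model on $\Z^d$ has a unique measure of maximal entropy, namely, the limit of its finite volume stationary distributions.
\end{corollary}

The harmonic model is the compact group of all $\theta\in(\R/\Z)^{\Z^d}$ such that $2d\,\theta(g)=\sum_{s\in S}\theta(g+s)$ for every $g$. Its Haar measure has entropy $h(\cR)$, and Schmidt and Verbitskiy \cite{SV} constructed continuous equivariant maps from $\cR$ onto it. Entropy does not increase under factor maps. Hence $\nu$ is the only invariant measure on $\cR$ that such a map can send to Haar measure.

\subsection{The hypotheses}

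The assumption that $G$ is not virtually cyclic was used only in Proposition \ref{prop:partition} $ii)$, to make the lower bounds add up to one. It cannot be removed, since the ladder of \cite{JL} is a Cayley graph of $\Z\times\Z/2\Z$. Amenability was used only in Section \ref{sec:unique}. In particular, Theorem \ref{thm:stability} and Corollary \ref{cor:ld} also hold on all non-amenable Cayley graphs.

In the dissipative case, Schmidt and Verbitskiy also proved that the measure of maximal entropy is Bernoulli. Theorem \ref{thm:stability} controls marginals on bounded windows and does not provide a coupling of whole configurations. It gives completely positive entropy, but we do not know whether $\nu$ is Bernoulli for all the groups considered here.

\end{document}
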